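# Truly Subquadratic Message Complexity for Symmetry Breaking and Breadth-First Search

Claude

*Autonomous unpublished manuscript*

**Abstract.** The study of message complexity asks how much of a network must be used in order to solve a problem on it. If every vertex initially knows the identifiers of its neighbors (the KT₁ model), then most edges can sometimes stay silent. King, Kutten and Thorup [PODC'15] build a minimum spanning tree with $\tilde O(n)$ messages. Pai, Pandurangan, Pemmaraju and Robinson [PODC'21] find a $(\Delta+1)$-coloring with $\tilde O(n^{3/2})$ messages, and leave open whether a maximal independent set (MIS) can also be found with $o(m)$ messages. For MIS, maximal matching (MM) and breadth-first search (BFS), no CONGEST algorithm with polynomially many rounds was known to send $O(n^{2-\varepsilon})$ messages, for any $\varepsilon>0$.

We give such algorithms for all three problems. With high probability, we compute an MIS and an MM with $O(n^{1.94})$ messages in $\tilde O(n)$ rounds, and an exact BFS tree with $O(n^{1.97})$ messages in $\tilde O(n^2)$ rounds. We follow the plan that Antaki, Liu and Solomon used for dynamic networks: the low-degree vertices decide first, and a nearby leader extends their decision to the high-degree vertices. The extension rests on a new labeling scheme. With labels of $O(n^{0.94})$ bits, the two endpoints of any edge can compute additive shares of the bit that says whether the edge joins two given vertex sets. Graph sketches can then be applied to induced subgraphs as well as to cuts.

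## 1 Introduction

The classical distributed graph algorithms communicate over every edge. On a network with $n$ vertices and $m$ edges they send $\Omega(m)$ messages, which may be quadratic in the size of their output. This cost is unavoidable for basic tasks when vertices know nothing about their neighbors [KPPRT15, PPPRR17]. In many networks, however, a processor knows the addresses at the far ends of its links. The KT₁ model of Awerbuch et al. [AGPV90] captures this knowledge.

Awerbuch et al. showed that algorithms which only compare identifiers still need $\Omega(m)$ messages for broadcast. King, Kutten and Thorup [KKT15] later hashed the identifiers and obtained a minimum spanning tree with $\tilde O(n)$ messages of $O(\log n)$ bits each. Given exponentially many rounds, one can even solve every graph problem with $\tilde O(n)$ messages, by encoding data in the times at which messages are sent (see [Rob21]). We therefore allow only polynomially many rounds, so that the timing of a message conveys $O(\log n)$ bits.

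Pai et al. [PPPR21] asked whether symmetry can be broken with $o(m)$ messages in this setting. They gave a positive answer for coloring on sufficiently dense graphs, and left the case of MIS open. The obstacle is common to many problems. Once part of the solution is fixed, the algorithm must continue on the subgraph induced by the undecided vertices. A vertex knows whether it is undecided, but finding its undecided neighbors appears to require asking all of them. We show that it does not.

**Related Work for MIS.** The algorithm of Luby [Lub86] sends $\tilde O(m)$ messages. Without knowledge of the neighbors, $\Omega(n^2)$ messages are necessary [PPPRR17]. In KT₁, Pai et al. [PPPR21] proved an $\Omega(n^2)$ lower bound for comparison-based algorithms and an $\Omega(n)$ lower bound for general ones. They also obtained $\tilde O(n^{3/2})$ messages in the stronger KT₂ model, where a vertex knows the adjacency lists of its neighbors. This is the closest earlier result. To the best of our knowledge, no $O(n^{2-\varepsilon})$ bound was known in KT₁, for either MIS or MM.

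**Related Work for Spanning Trees.** The result of [KKT15] has been extended to trade-offs between time and messages [GK18, GP18, IKM26] and to asynchronous networks [MK21]. Mashreghi and King [MK19] use such techniques to build a tree that preserves distances from a source up to an additive $O(\sqrt n)$ term. We know of no earlier $O(n^{2-\varepsilon})$ bound for an exact BFS tree. Such a bound cannot hold for all problems: exact minimum vertex cover, for example, needs nearly cubically many messages [DPPPR24].

### 1.1 Our Contributions

**Maximal independent set.** We reduce the distributed problem to a labeling problem in which no graph appears. The reduction builds on the treatment of low-degree and high-degree vertices by Antaki, Liu and Solomon [ALS22].

A *product sharing scheme* of size $n$ and length $k$ consists of an encoder and two fixed functions $\mathrm{Left}$ and $\mathrm{Right}$. The encoder maps any two vectors $a,b\in\mathbb F_2^n$ to labels $\ell_1,\dots,\ell_n,r_1,\dots,r_n$ of $k$ bits each, such that
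$$\mathrm{Left}(\ell_i,i,j)+\mathrm{Right}(r_j,i,j)=a_ib_j \quad\text{in }\mathbb F_2,\qquad\text{for all } i,j\in[n].$$
Length $n+1$ is trivial, since $\ell_i$ can hold $a_i$ and all of $b$.

**Theorem 1.1.** *Let $\gamma\in[1/2,1]$, and suppose that for every $n$ there is a product sharing scheme of size $n$ and length $\tilde O(n^\gamma)$. Then an MIS can be computed in the KT₁ CONGEST model, with high probability, using $\tilde O(n^{1+\gamma})$ messages and $\tilde O(n)$ rounds.*

Our main technical result is that the trivial length can be improved by a polynomial factor. Let $\mathsf H$ denote the binary entropy function.

**Theorem 1.2.** *For every $n\ge2$ there is a product sharing scheme of size $n$ and length $O(n^{\gamma_0}\log^3 n)$, where*
$$\gamma_0=\frac{2\,\mathsf H(1/4)}{\mathsf H(1/3)+\mathsf H(1/4)}<0.9382 .$$
*The encoder and the two functions are deterministic and run in polynomial time.*

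Together the two theorems answer the question of [PPPR21] for MIS.

**Corollary 1.3.** *An MIS of any $n$-vertex network can be computed in the KT₁ CONGEST model, with high probability, using $O(n^{1.94})$ messages and $\tilde O(n)$ rounds.*

As with the coloring algorithm of [PPPR21], the bound is $o(m)$ when the graph is dense enough. We do not claim that the exponent is optimal, and for $m\le n^{1+\gamma_0}$ we do not improve on the classical algorithms.

**Other problems.** The same tools give two further results.

**Theorem 1.4.** *A maximal matching, and hence a 2-approximate minimum vertex cover, can be computed in the KT₁ CONGEST model, with high probability, using $O(n^{1.94})$ messages and $\tilde O(n)$ rounds.*

**Theorem 1.5.** *A BFS tree and the exact distances from a given source can be computed in the KT₁ CONGEST model, with high probability, using $O(n^{1.97})$ messages and $\tilde O(n^2)$ rounds.*

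### 1.2 Paper Organization

Section 2 outlines the proofs, and Section 3 fixes the model. Section 4 constructs the product sharing scheme. Section 5 uses it to list edges among the high-degree vertices. We apply this procedure to MM and BFS in Section 6, and to MIS in Section 7.

## 2 Proof Overview and Technical Challenges

Suppose that a leader could name two vertex sets $A$ and $B$, and obtain the edges between them whenever there are only $\tilde O(n)$ such edges. Standard sampling arguments would then give an MIS after $O(\log n)$ requests. Three difficulties arise in serving a request with $O(n^{2-\varepsilon})$ messages.

**Challenge 2.1.** *The leader may be far from most vertices. Sending just one $n$-bit set down a spanning tree can cost $\tilde\Omega(n^2)$ messages.*

Here we use the idea of [ALS22], who maintain an MIS under edge updates. Following Gupta and Khan [GK21], they give priority to the low-degree vertices, which can afford to talk to all their neighbors. A high-degree vertex is redesignated as low-degree when a local computation finds its degree too small. The remaining high-degree vertices are handled by a leader, inside a subgraph of small diameter, without changing the decisions of the low-degree vertices.

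We take the same steps with a threshold $\tau$. A vertex becomes low-degree as soon as it has at most $\tau$ high-degree neighbors. At most $n\tau$ edges then touch low-degree vertices, and a classical algorithm handles them first. In [ALS22] the subgraph that remains has few edges, whereas ours may be the entire graph. However, its minimum degree exceeds $\tau$. Each of its components is therefore dominated by a tree with $\tilde O(n/\tau)$ vertices, and the leader can afford to send $A$ and $B$ to all of this tree. Every high-degree vertex is now one hop from a vertex that knows the whole request.

**Challenge 2.2.** *Graph sketches find the edges that leave a set, but we need the edges that join two sets.*

An edge $uv$ leaves $A$ exactly when $1_A(u)+1_A(v)=1$ in $\mathbb F_2$. One summand is known to $u$ and the other to $v$. A linear function of the cut is therefore a sum of values that the vertices compute on their own [AGM12, KKM13, KKT15]. Our condition is the product $1_A(u)1_B(v)$. A product sharing scheme turns it into a sum of the same kind, at the price of one label per vertex. The leader can then test a block of the adjacency matrix for a wanted edge, and locate all wanted edges by subdividing blocks.

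**Challenge 2.3.** *A label of $o(n)$ bits must serve $n$ possible neighbors, although it cannot record which of them lie in $B$.*

We name the indices by vectors $x$ and $y$ of weight $7t$, for $t=\Theta(\log n)$, and write $a_i=P(x)$ and $b_j=Q(y)$ for polynomials of degree $7t$. A polynomial of degree $6t$ has polynomially fewer than $n$ coefficients, so it fits in a label. Any polynomial in $(x,y)$ of total degree at most $12t$ can thus be shared, since each monomial has degree at most $6t$ on one of the two sides. This splitting is known from simultaneous-message protocols [BGKL03], and also underlies [CLP17].

The product $P(x)Q(y)$ has degree $14t$, which is too large. We rewrite both factors in terms of $z=x+y$. One endpoint or the other can evaluate each of the resulting correction terms, much as in Beaver's multiplication protocol [Bea91]. What remains depends on $z$, apart from factors of total degree less than $2t$. Two typical names overlap, so $z$ has weight at most $10t$, and all monomials of larger degree in $z$ vanish. This brings the degree below $12t$. The use of typical pairs was suggested by the dense Ruzsa–Szemerédi graphs of [AMS12], and is also familiar from non-rigidity proofs [AW17].

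## 3 Preliminaries

The network is a simple undirected graph $G=(V,E)$ with $n$ vertices. We identify each vertex with its identifier in $\{0,\dots,N-1\}$, where $N=n^{O(1)}$. Every vertex knows $n$, $N$, its own identifier and those of its neighbors. All vertices start in the same round and have private random bits. In each synchronous round, a vertex may send one message of $O(\log n)$ bits, called a *word*, over each of its edges. At the end, every vertex must know its own part of the output.

"With high probability" (w.h.p.) means with probability $1-n^{-c_0}$, for any desired constant $c_0$. It refers to both correctness and the message bound. The letter $c$ denotes a constant that is sufficiently large in terms of $c_0$. The notation $\tilde O$ hides factors polylogarithmic in $n$. Each subroutine receives a fixed window of rounds, so all vertices know when the next one begins.

We use two known results.

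**Theorem 3.1 ([KKT15]).** *In this model, suppose that the edges have distinct $O(\log n)$-bit weights known to their endpoints. Then a minimum spanning forest can be computed w.h.p. with $\tilde O(n)$ messages and $\tilde O(n)$ rounds.*

**Theorem 3.2 ([Lub86, II86]).** *An MIS and a maximal matching can be computed w.h.p. in $O(\log n)$ CONGEST rounds. On a graph with $m'$ edges this takes $O(m'\log n)$ messages.*

## 4 Product Sharing via Low-Degree Polynomials

This section proves Theorem 1.2. We first handle pairs of indices whose names overlap enough, and then remove this restriction.

### 4.1 Names and Good Pairs

Fix an integer $t\ge1$. Let $D$ be the disjoint union of two copies $D_1,D_2$ of $\mathbb Z_{12t}$.

- A *left name* is a subset of $D$ with $4t$ elements in $D_1$ and $3t$ elements in $D_2$.
- A *right name* is a subset of $D$ with $3t$ elements in $D_1$ and $4t$ elements in $D_2$.

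Let $\mathcal L$ and $\mathcal R$ be the families of left and right names. A pair $(I,J)\in\mathcal L\times\mathcal R$ is *good* if $|I\cap J|\ge 2t$.

**Observation 4.1.** *Every pair $(I,J)\in\mathcal L\times\mathcal R$ has $|I\cap J|\le 6t$. A good pair has $|I\triangle J|\le10t$.*

*Proof.* The intersection has at most $3t$ elements in each copy, and $|I\triangle J|=14t-2|I\cap J|$. ∎

We identify a subset of $D$ with its indicator vector in $\mathbb F_2^D$. All polynomials in this section are over $\mathbb F_2$ and are regarded as functions. We keep them multilinear by replacing the square of a variable with the variable itself, which raises no degree. For $S\subseteq D$ we write $x^S=\prod_{d\in S}x_d$. Thus $x^S$ equals $1$ at $x=I$ exactly when $S\subseteq I$.

**Lemma 4.2.** *Let $(a_I)_{I\in\mathcal L}$ and $(b_J)_{J\in\mathcal R}$ be arbitrary bits. There are polynomials $f_I,g_I,g'_I$ for each $I\in\mathcal L$, and $e_J$ for each $J\in\mathcal R$, all in $24t$ variables and of degree at most $6t$, such that every good pair satisfies*
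$$a_Ib_J=f_I(J)+g_I(J)\,g'_I(J)+e_J(I).$$

*Proof.* Let $P(x)=\sum_{T\in\mathcal L}a_Tx^T$ and $Q(y)=\sum_{T\in\mathcal R}b_Ty^T$. All names have size $7t$, so $P(I)=a_I$ for $I\in\mathcal L$ and $Q(J)=b_J$ for $J\in\mathcal R$.

Write $z_d$ for the linear polynomial $x_d+y_d$. Since $x_d=y_d+z_d$, we have $x^T=\sum_{R\subseteq T}y^Rz^{T\setminus R}$, and symmetrically for $y^T$. Hence $P=P_0+P_1$ and $Q=Q_0+Q_1$, where
$$P_0=\sum_{T\in\mathcal L}a_T\sum_{\substack{R\subseteq T\\|R|<t}}y^Rz^{T\setminus R},\qquad P_1=\sum_{T\in\mathcal L}a_T\sum_{\substack{R\subseteq T\\|R|\ge t}}y^Rz^{T\setminus R},$$
$$Q_0=\sum_{T\in\mathcal R}b_T\sum_{\substack{R\subseteq T\\|R|<t}}x^Rz^{T\setminus R},\qquad Q_1=\sum_{T\in\mathcal R}b_T\sum_{\substack{R\subseteq T\\|R|\ge t}}x^Rz^{T\setminus R}.$$
These are polynomials in $(x,y)$. At any point $(I,J)\in\mathcal L\times\mathcal R$,
$$a_Ib_J=(P_0+P_1)\,b_J=P_0Q_0+P_0Q_1+P_1b_J. \tag{1}$$
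We treat the three terms in reverse order.

*The term $P_1b_J$.* Each summand of $P_1$ has $|T\setminus R|\le6t$, so $P_1$ has degree at most $6t$ in $x$.

*The term $P_0Q_1$.* For the same reason, $Q_1$ has degree at most $6t$ in $y$. Set $g'_I(y)=Q_1(I,y)$.

Every monomial $y^S$ of $P_0(I,y)$ has $S\subseteq T$ for some left name $T$. If this monomial is nonzero at a right name $J$, then $S\subseteq T\cap J$, and so $|S|\le6t$ by Observation 4.1. Let $g_I$ be $P_0(I,y)$ with all monomials of degree above $6t$ deleted. Then $g_I(J)=P_0(I,J)$ for every $J\in\mathcal R$.

*The term $P_0Q_0$.* As functions, $z_d^2=z_d$. Therefore $P_0Q_0$ is a sum of terms
$$a_Tb_{T'}\;y^Rx^{R'}z^W,\qquad\text{where } |R|,|R'|<t \text{ and } W=(T\setminus R)\cup(T'\setminus R').$$
At $(I,J)$, the factor $z^W$ is nonzero only if $W\subseteq I\triangle J$. Let $F$ be the sum of the terms with $|W|\le10t$. By Observation 4.1, $F$ agrees with $P_0Q_0$ on all good pairs.

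The total degree of $F$ in $(x,y)$ is less than $12t$. Expand $F$ into monomials in $x$ and $y$. Let $F'$ collect those of degree at most $6t$ in $y$, and let $F''$ collect the rest. Then $F''$ has degree less than $6t$ in $x$.

Finally, set $f_I(y)=F'(I,y)$ and $e_J(x)=F''(x,J)+b_JP_1(x,J)$. All four polynomials have degree at most $6t$, and on a good pair (1) is the claimed identity. ∎

### 4.2 Extending from Good Pairs to All Pairs

For $\sigma\in\mathbb Z_{12t}$, let $J+\sigma$ be the right name obtained by adding $\sigma$ to every element of $J$ within its own copy.

**Lemma 4.3.** *For every $(I,J)\in\mathcal L\times\mathcal R$ there is a shift $\sigma$ such that $(I,J+\sigma)$ is good.*

*Proof.* An element of $I$ and an element of $J$ in the same copy are aligned by exactly one shift. Hence the average of $|I\cap(J+\sigma)|$ over all shifts is $(4t\cdot3t+3t\cdot4t)/(12t)=2t$. ∎

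*Proof of Theorem 1.2.* Let $t$ be the least positive integer with $\binom{12t}{4t}\binom{12t}{3t}\ge n$. Fix distinct left names $I_1,\dots,I_n$ and distinct right names $J_1,\dots,J_n$.

For each shift $\sigma$, the encoder applies Lemma 4.2 with the bit $a_i$ on the name $I_i$, the bit $b_j$ on the name $J_j+\sigma$, and zero on all other names. The label $\ell_i$ lists the coefficients of the three polynomials of $I_i$, for every $\sigma$. The label $r_j$ lists those of the polynomial of $J_j+\sigma$, for every $\sigma$.

Given $i$ and $j$, both functions find the least $\sigma$ for which $I=I_i$ and $J=J_j+\sigma$ form a good pair. This shift exists by Lemma 4.3 and does not depend on $a$ or $b$. Using the polynomials for this shift, $\mathrm{Left}$ returns $f_I(J)+g_I(J)g'_I(J)$ and $\mathrm{Right}$ returns $e_J(I)$. Their sum is $a_ib_j$.

To bound the length, we use the standard estimates
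$$\frac{2^{d\,\mathsf H(w/d)}}{d+1}\le\binom dw\le\sum_{i\le w}\binom di\le2^{d\,\mathsf H(w/d)}\qquad(w\le d/2).$$
A label holds at most $36t$ polynomials, each with at most $2^{24t\,\mathsf H(1/4)}$ coefficients. The minimality of $t$ gives
$$2^{12(t-1)(\mathsf H(1/3)+\mathsf H(1/4))}\le(12t)^2\,n.$$
Thus $t=O(\log n)$ and $2^{24t\,\mathsf H(1/4)}=O((t^2n)^{\gamma_0})$, so the length is $O(n^{\gamma_0}\log^3n)$. The numerical bound follows from $\mathsf H(1/4)=0.81127\ldots$ and $\mathsf H(1/3)=0.91829\ldots$.

All polynomials involved have $O(\log n)$ variables, and all sums defining them have $2^{O(t)}$ terms. They can therefore be computed in polynomial time. ∎

## 5 Listing Edges among High-Degree Vertices

From now on, fix $\gamma\in[1/2,1]$ and product sharing schemes of length $\tilde O(n^\gamma)$. Let $\tau\in[\sqrt n,n]$ be a threshold, which each application will choose.

### 5.1 High-Degree/Low-Degree Partitioning

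Initially all vertices are *high-degree*. In each of $n$ rounds, every high-degree vertex counts the neighbors from which it has received no notification. If there are at most $\tau$, it becomes *low-degree* and notifies those neighbors.

Let $V_L$ and $V_H$ be the final sets of low-degree and high-degree vertices, and let $G_H=G[V_H]$. An edge is *light* if it has an endpoint in $V_L$. We write $\Gamma(v)$ for the set of neighbors of $v$ in $G_H$.

**Lemma 5.1.** *The procedure sends at most $n\tau$ messages. There are at most $n\tau$ light edges, and each vertex knows which of its edges are light. Every $v\in V_H$ has $|\Gamma(v)|>\tau$.*

*Proof.* Each vertex sends at most $\tau$ notifications. Every light edge carries a notification, from an endpoint that became low-degree no later than the other. A vertex of $V_H$ never sends a notification, so it receives one from each low-degree neighbor. All edges of a vertex of $V_L$ are light.

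If no vertex changes its designation in some round, then none does so later. Hence the process is stable after $n$ rounds, which gives the last claim. ∎

We next connect the high-degree vertices through a few *hubs*. Random dominating vertices have been used for a similar purpose in [GK18, GP18, MK21].

**Lemma 5.2.** *W.h.p., the following can be built with $\tilde O(n^2/\tau)$ messages in $\tilde O(n)$ rounds. Each component $C$ of $G_H$ has $\beta_C\ge1$ hubs, one of which is its leader, and $\sum_C\beta_C=\tilde O(n/\tau)$. Every other vertex of $C$ is assigned to an adjacent hub. The hubs of $C$ lie on a tree in $G_H$, called the backbone, that is rooted at the leader and has at most $3\beta_C$ vertices.*

*Proof.* Each vertex of $V_H$ becomes a hub with probability $\min\{1,c\ln n/\tau\}$. By Lemma 5.1 and the Chernoff bound, w.h.p. every vertex of $V_H$ has a hub among its neighbors in $G_H$, and there are $\tilde O(n/\tau)$ hubs. The hubs announce themselves to their neighbors, using $\tilde O(n^2/\tau)$ messages. Each non-hub picks one adjacent hub and informs it. The picked edges form disjoint stars.

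Apply Theorem 3.1 to $G_H$, with every star edge lighter than every other edge and ties broken by identifiers. The resulting tree of $C$ contains all $|C|-\beta_C$ star edges of $C$, and hence exactly $\beta_C-1$ other edges. A non-hub that touches none of these other edges is a leaf. Deleting all such leaves gives a tree with at most $\beta_C+2(\beta_C-1)$ vertices. Electing its smallest hub as the leader and rooting the tree there takes $O(|C|)$ messages and rounds. ∎

We regard each hub as assigned to itself. Costs inside a component will be measured in units of
$$\mu_C=|C|\,n^\gamma+n\beta_C,\qquad\text{where}\qquad\sum_C\mu_C=\tilde O\!\left(n^{1+\gamma}+n^2/\tau\right). \tag{2}$$

**Observation 5.3.** *Each of the following takes $\tilde O(n\beta_C)$ messages and $\tilde O(n)$ rounds:*

1. *sending $\tilde O(n)$ words from the leader to all hubs of $C$;*
2. *computing at the leader the sum of vectors held by the hubs, each consisting of $\tilde O(n)$ one-word field elements;*
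3. *exchanging $O(1)$ words between the leader and each vertex of $C$.*

*Proof.* Pipeline the words along the backbone. Each backbone edge carries $\tilde O(n)$ words. In the third task, each vertex also exchanges $O(1)$ words with its hub. ∎

In particular, we may assume that all hubs of $C$ know the list of vertices of $C$.

### 5.2 Distributing the Shares

The scheme is indexed by a range of linear size, whereas identifiers come from a range of size $N$. We bridge the gap by hashing, in the manner of a Bloomier filter [CKRT04].

**Lemma 5.4.** *Suppose that the leader of $C$ holds sets $A,B\subseteq C$. After $\tilde O(\mu_C)$ messages and $\tilde O(n)$ rounds, every $u\in C$ can compute two bits $\lambda_u(v)$ and $\rho_u(v)$ from any identifier $v$, such that*
$$\lambda_u(v)+\rho_v(u)=1_A(u)\,1_B(v)\qquad\text{for all }u,v\in C.$$

*Proof.* Take a universal family of hash functions from the identifiers to $[2n]$, with polynomially many members. A function *isolates* $u\in C$ if no other vertex of $C$ has the same value as $u$. A random member isolates a given vertex with probability at least $1/2$. So for any subset of $C$, some member isolates at least half of it.

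Choosing such members greedily gives $h_1,\dots,h_q$, with $q=O(\log n)$, such that every vertex of $C$ is isolated by one of them. Let $\pi(u)$ be the least index of a function that isolates $u$. All hubs compute the same functions from the list of $C$.

The leader sends $A$ and $B$ to the hubs. For $i\in[q]$, let $a^i\in\mathbb F_2^{2n}$ be the indicator vector of $\{h_i(u):u\in A,\ \pi(u)=i\}$. Define $b^i$ from $B$ in the same way. By isolation, for $u\in C$ the entry $a^i_{h_i(u)}$ equals $1$ exactly when $u\in A$ and $\pi(u)=i$. Therefore
$$1_A(u)\,1_B(v)=\sum_{i,j\in[q]}a^i_{h_i(u)}\,b^j_{h_j(v)}. \tag{3}$$

Every hub runs the encoder of size $2n$ on each pair $(a^i,b^j)$, and all hubs obtain the same labels $\ell^{ij}_\bullet$ and $r^{ij}_\bullet$. A hub sends each vertex $u$ assigned to it the hash functions and the labels $\ell^{ij}_{h_i(u)}$ and $r^{ij}_{h_j(u)}$, for all $i,j$. This is $\tilde O(n^\gamma)$ words per vertex, sent over one edge. Define
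$$\lambda_u(v)=\sum_{i,j}\mathrm{Left}\big(\ell^{ij}_{h_i(u)},h_i(u),h_j(v)\big),\qquad \rho_v(u)=\sum_{i,j}\mathrm{Right}\big(r^{ij}_{h_j(v)},h_i(u),h_j(v)\big).$$
The claim now follows from (3). ∎

### 5.3 The Listing Algorithm

A *filter* is a function $\phi$ from ordered pairs of identifiers to $\{0,1\}$ that is described by $O(1)$ words. Given $A,B\subseteq C$ and a filter, the leader wants the set
$$\Pi=\{(u,v)\in A\times B:\ uv\in E,\ \phi(u,v)=1\}.$$
It may report an *overflow* instead if $|\Pi|$ exceeds $s=\lceil2cn\ln n\rceil$. When we omit the filter, it is identically $1$.

Sort $C$ by identifier, and let $\mathcal P_0=\{C\}$. Obtain $\mathcal P_{i+1}$ from $\mathcal P_i$ by splitting each part with at least two vertices into two consecutive halves, as equal as possible. For $L=\lceil\log_2|C|\rceil$, the parts of $\mathcal P_L$ are singletons. For $i\le L$, the partition $\mathcal P_i$ has at most $2^i$ parts, each of size at most $2|C|/2^i$.

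A *block* of level $i$ is a product $X\times Y$ with $X,Y\in\mathcal P_i$. It is specified by the first and last identifiers of $X$ and of $Y$.

Let $\mathbb K$ be a field of characteristic $2$ whose size is polynomial in $n$ and at least $N^2n^{c}$. For $\zeta\in\mathbb K$, the *fingerprint* of a block is
$$\Phi(X,Y)=\sum_{(u,v)\in\Pi\cap(X\times Y)}\zeta^{Nu+v}.$$
Put $w(u,v)=\phi(u,v)\zeta^{Nu+v}$. Since $\mathbb F_2\subseteq\mathbb K$, Lemma 5.4 gives
$$\Phi(X,Y)=\sum_{u\in X}\ \sum_{v\in\Gamma(u)\cap Y}\lambda_u(v)\,w(u,v)\;+\;\sum_{v\in Y}\ \sum_{u\in\Gamma(v)\cap X}\rho_v(u)\,w(u,v). \tag{4}$$
Each inner sum can be computed by a single vertex without contacting its neighbors. Indeed, $u$ knows $\Gamma(u)$, and $\Gamma(u)\subseteq C$, so the first and last identifiers of $Y$ determine $\Gamma(u)\cap Y$.

> **Algorithm 1: List$(A,B,\phi)$**
>
> 1. Distribute the shares for $A$ and $B$ by Lemma 5.4.
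> 2. The leader draws a fresh uniform $\zeta\in\mathbb K$ and sends $\zeta$ and $\phi$ to all of $C$. The only *candidate* of level $0$ is $C\times C$.
> 3. For $i=0,\dots,L$:
>    - The leader sends the candidates of level $i$ to the hubs.
>    - For each candidate $X\times Y$, every hub asks its assigned vertices in $X\cup Y$ for their inner sums in (4), and adds the replies.
>    - The totals are summed along the backbone. A candidate *survives* if its fingerprint is nonzero.
>    - If more than $s$ candidates survive, report an overflow and stop. Otherwise, if $i<L$, the next candidates are the blocks of level $i+1$ contained in survivors.
> 4. Return the pairs that form the survivors of level $L$.

### 5.4 Analysis

**Lemma 5.5.** *Algorithm 1 uses $\tilde O(\mu_C)$ messages and $\tilde O(n)$ rounds. W.h.p., it returns $\Pi$ if $|\Pi|\le s$, and reports an overflow otherwise.*

*Proof.* A block that misses $\Pi$ has fingerprint zero. The fingerprint of any other block is a nonzero polynomial in $\zeta$ of degree less than $N^2$, so it vanishes with probability at most $n^{-c}$. There are $O(n^2)$ blocks. Thus, w.h.p., the survivors at each level reached are exactly the blocks that meet $\Pi$. There are at most $|\Pi|$ such blocks at every level, and exactly $|\Pi|$ at level $L$. This proves correctness.

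Level $i$ has at most $\min\{4^i,4s\}\le2^{i+1}\sqrt s$ candidates. Each causes $O(|C|/2^i)$ messages between hubs and their assigned vertices. This gives $O(|C|\sqrt s)=\tilde O(|C|n^\gamma)$ messages per level, as $\gamma\ge1/2$. A single vertex is asked about at most $4s$ candidates, so these exchanges take $O(s)$ rounds.

The traffic on the backbone is covered by Observation 5.3, and the first step by Lemma 5.4. There are $O(\log n)$ levels, which gives the stated bounds. ∎

All our applications repeatedly halve a degree bound $\Delta$. The *scales* are the values $\Delta=2^{\lceil\log_2n\rceil},\dots,4,2,1$, in this order. A *$\Delta$-sample* of a set contains each element independently with probability $p_\Delta=\min\{1,c\ln n/\Delta\}$. The leader draws these samples locally. Note that $p_1=1$ and
$$(1-p_\Delta)^{\Delta/2}\le n^{-c/2}. \tag{5}$$

**Observation 5.6.** *If every vertex of $B$ has at most $\Delta$ neighbors in $A$, and $S$ is a $\Delta$-sample of $A$, then w.h.p. List$(S,B)$ does not overflow.*

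*Proof.* A vertex of $B$ has at most $c\ln n$ neighbors in $S$ in expectation. By the Chernoff bound, it has more than $2c\ln n$ with probability at most $n^{-c/3}$. A union bound over $B$ completes the proof. ∎

Our algorithms make polynomially many calls to List, each with a fresh $\zeta$. W.h.p. all of them behave as in Lemma 5.5, so below we analyze the algorithms with an error-free List.

## 6 Maximal Matching and Breadth-First Search

### 6.1 Maximal Matching

Set $\tau=\sqrt n$ and build the structures of Section 5.1. We first compute a maximal matching of the graph formed by the light edges, using Theorem 3.2. Any edge whose endpoints are both still free lies in $G_H$. In each component $C$, the leader learns the set $U$ of free vertices. It then simulates a random matching procedure in the style of [II86].

> **Algorithm 2: Matching the high-degree vertices**
>
> For each scale $\Delta$, repeat $\lceil c\ln n\rceil$ times:
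> 1. Draw a pairwise independent hash function from unordered pairs of identifiers to $\{0,\dots,4\Delta-1\}$. Let $\phi$ accept the pairs that hash to $0$.
> 2. Call List$(U,U,\phi)$. On an overflow, skip the next step.
> 3. Add to the matching every listed edge that shares no endpoint with another listed edge, and remove its endpoints from $U$.

**Lemma 6.1.** *W.h.p., $G[U]$ has maximum degree at most $\Delta/2$ after scale $\Delta$.*

*Proof.* By induction, the maximum degree is at most $\Delta$ throughout the scale. Consider a repetition that starts with a vertex $v$ of degree above $\Delta/2$ in $G[U]$.

An edge of $G[U]$ is accepted with probability $1/(4\Delta)$. Conditioned on this, pairwise independence and a union bound show that none of its at most $2\Delta$ adjacent edges is accepted, with probability at least $1/2$. For different edges at $v$, these events are disjoint. So one of them occurs with probability at least $\frac\Delta2\cdot\frac1{8\Delta}=\frac1{16}$.

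The expected size of $\Pi$ is at most $n/4$, and $s\ge8n$. By Markov's inequality, an overflow has probability at most $1/32$. Hence $v$ is matched with probability at least $1/32$, whatever happened earlier.

Degrees in $G[U]$ never increase. Thus $v$ ends the scale in $U$ with degree above $\Delta/2$ with probability at most $n^{-c/32}$. Take a union bound over vertices and scales. ∎

*Proof of Theorem 1.4.* After the last scale $G[U]$ has no edges, so the matching is maximal. Each leader tells the newly matched vertices their partners. The matched vertices form a 2-approximate minimum vertex cover.

The preprocessing and the light edges cost $\tilde O(n^{3/2})$ messages. Each component makes $O(\log^2n)$ calls to List, and the components work in parallel. By Lemma 5.5 and (2), the total is $\tilde O(n^{1+\gamma})$ messages and $\tilde O(n)$ rounds. Theorem 1.2 allows $\gamma=\gamma_0$. ∎

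### 6.2 Breadth-First Search

Set $\tau=n^{(1+\gamma)/2}$ and build the structures of Section 5.1. Let $L_i$ be the set of vertices at distance $i$ from the source. The algorithm has phases $i=0,\dots,n-1$, of $\tilde O(n)$ rounds each. Initially only the source is *discovered*.

> **Algorithm 3: Phase $i$ of BFS**
>
> 1. Each vertex discovered at distance $i$ sends an offer over its light edges. If it is high-degree, it also reports to its leader.
> 2. A leader that receives no report stays silent. Otherwise, let $A$ be the set of vertices that reported in this phase. Let $B$ be the set of vertices of its component that have never reported.
> 3. For each scale $\Delta$, the leader draws a $\Delta$-sample $S$ of $A$ and calls List$(S,B)$. For every $v$ that occurs in a listed pair $(u,v)$, it records one such $u$ and removes $v$ from $B$.
> 4. The leader forwards each recorded $u$ to its vertex $v$, as an offer from $u$.
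> 5. An undiscovered vertex that holds an offer becomes discovered at distance $i+1$, and takes the origin of one offer as its parent.

**Invariant 6.2.** *At the start of phase $i$, the discovered vertices are those of $L_0\cup\dots\cup L_i$. Each knows its distance and, except for the source, a parent in the preceding layer.*

**Lemma 6.3.** *W.h.p., Invariant 6.2 holds in all phases.*

*Proof.* Assume that it holds at the start of phase $i$. We claim that at the start of scale $\Delta$, every vertex of $B$ has at most $\Delta$ neighbors in $A$. This is trivial for the first scale. If it holds at scale $\Delta$, then w.h.p. the call does not overflow, by Observation 5.6. By (5), w.h.p. every vertex of $B$ with more than $\Delta/2$ neighbors in $A$ has one in $S$ and is removed. This proves the claim, and shows that no vertex left in $B$ after the last scale has a neighbor in $A$.

A vertex of $L_{i+1}$ is joined to $L_i$ by a light edge or by an edge of $G_H$. It receives an offer in Step 1 in the first case, and in Step 4 in the second. Conversely, every offer originates at a neighbor in $L_i$, so an undiscovered vertex that holds one lies in $L_{i+1}$. ∎

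*Proof of Theorem 1.5.* Lemma 6.3 gives correctness, and the number of rounds is $\tilde O(n^2)$. The preprocessing and the offers over light edges cost $\tilde O(n\tau+n^2/\tau)$ messages in total.

A component $C$ does further work in phase $i$ only if it meets $L_i$. In that case, Lemma 5.1 shows that $C$ has more than $\tau$ vertices in $L_{i-1}\cup L_i\cup L_{i+1}$. Each vertex is counted for at most three values of $i$. So $C$ works in at most $3n/\tau$ phases, at a cost of $\tilde O(\mu_C)$ messages each. By (2), the total is
$$\tilde O\left(n\tau+\frac n\tau\Big(n^{1+\gamma}+\frac{n^2}\tau\Big)\right)=\tilde O\big(n^{(3+\gamma)/2}\big).$$
For $\gamma=\gamma_0$ the exponent is less than $1.9691$. ∎

## 7 Maximal Independent Set

### 7.1 Algorithm Overview

Set $\tau=\sqrt n$ and build the structures of Section 5.1. The endpoints of every light edge exchange their designations.

As in [ALS22], the low-degree vertices go first and ignore their high-degree neighbors. They compute an MIS $M_L$ of $G[V_L]$ by Theorem 3.2, and each vertex of $M_L$ informs all its neighbors. Only light edges are used for this. It remains to extend $M_L$ to the high-degree vertices that it does not dominate.

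### 7.2 Handling High-Degree Vertices

In each component $C$, the vertices with no neighbor in $M_L$ report to the leader. Let $U$ be the set of these vertices, and let $M_C=\emptyset$.

> **Algorithm 4: Extending $M_L$ within $C$**
>
> For each scale $\Delta$, the leader does the following.
> 1. Draw a $\Delta$-sample $S$ of $U$ and call List$(S,U)$.
> 2. Scan $S$ in order of identifiers, and select each vertex that has no previously selected neighbor.
> 3. Add the selected vertices to $M_C$. Remove them and their neighbors from $U$.
>
> Finally, the leader informs the vertices of $M_C$.

Since $S\subseteq U$, the list contains every edge needed for Steps 2 and 3.

**Invariant 7.1.** *At the start of scale $\Delta$, the graph $G[U]$ has maximum degree at most $\Delta$.*

### 7.3 Analysis

The next lemma is the usual residual-degree argument for the greedy algorithm on a random sample (see [BlFS12, GGKMR18]).

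**Lemma 7.2.** *W.h.p., Invariant 7.1 holds at every scale and no call overflows.*

*Proof.* The invariant is trivial at the first scale. Suppose that it holds at scale $\Delta$. By Observation 5.6, w.h.p. the call does not overflow.

To analyze the selection, scan all of $U$ in order of identifiers, and reveal whether a vertex is in $S$ only at its turn. Call a vertex *eligible* if it has no selected neighbor when its turn comes. Eligibility depends only on earlier coins.

Fix $v\in U$. If an eligible neighbor of $v$ is in $S$, then that neighbor is selected and $v$ leaves $U$. Also, every neighbor of $v$ that remains in $U$ was eligible. So if $v$ remains in $U$ with more than $\Delta/2$ remaining neighbors, its first $\lfloor\Delta/2\rfloor+1$ eligible neighbors exist and all lie outside $S$. By (5), this has probability at most $n^{-c/2}$. A union bound over vertices and scales completes the proof. ∎

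**Lemma 7.3.** *If no call overflows, then $M=M_L\cup\bigcup_CM_C$ is an MIS of $G$.*

*Proof.* Between scales, $U$ is exactly the set of vertices of $C$ that neither belong to $M_L\cup M_C$ nor have a neighbor in it. The vertices selected at one scale form an independent subset of $U$. No edge joins two different components of $G_H$. Hence $M$ is independent.

At the last scale $S=U$, so $U$ ends empty. Thus every vertex of $V_H$ is in $M$ or adjacent to it. The same holds for $V_L$, by the maximality of $M_L$ in $G[V_L]$. ∎

*Proof of Theorem 1.1.* Correctness follows from Lemmas 7.2 and 7.3. The partition, the backbones and the computation of $M_L$ use $\tilde O(n\tau+n^2/\tau)=\tilde O(n^{3/2})$ messages and $\tilde O(n)$ rounds.

Each component then makes $O(\log n)$ calls to List, in parallel with the other components. By Observation 5.3, Lemma 5.5 and (2), this part uses
$$\sum_C\tilde O(\mu_C)=\tilde O\big(n^{1+\gamma}+n^{3/2}\big)=\tilde O\big(n^{1+\gamma}\big)$$
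messages and $\tilde O(n)$ rounds. ∎

Taking $\gamma=\gamma_0<0.9382$ from Theorem 1.2 gives Corollary 1.3.
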